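\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{Linear spaces on cubic hypersurfaces and\\ integral decomposition of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $X$ be a very general complex cubic hypersurface of dimension $n$. We prove that the Fano variety of $s$-planes of $X$ is not stably rational for $c+2\log^*n\leq s\leq n^{1/3}$, where $c$ is an absolute constant and $\log^*$ is the iterated logarithm. In the same range, $CH_s(X)$ is not universally trivial, so the generalized decomposition of the diagonal of $X$, which exists rationally, does not exist integrally. The proof rests on the stable irrationality of very general complete intersections of one cubic and $s$ quadrics, in dimensions up to a tower of exponentials in $s$.
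\end{abstract}

\section{Introduction}

Cycles of small dimension on a cubic hypersurface are well understood up to torsion, by the following result of Esnault, Levine and Viehweg \cite{ELV}.

\begin{theo}\label{elv}
Let $X\subset\PP^{n+1}$ be a smooth complex cubic hypersurface. If $\binom{s+3}{2}\leq n+1$, then for $i\leq s$ the group $CH_i(X)\otimes\Q$ is generated by the class of a linear subspace $L_i\subset X$.
\end{theo}

The argument of Bloch and Srinivas \cite{BS}, in the form given by Paranjape \cite{Pa} and Laterveer \cite{La}, turns this into an equality
\begin{equation}\label{decomp}
e\Big(\Delta_X-\sum_{i=0}^s h^i\times L_i\Big)=Z\quad\text{in } CH^n(X\times X).
\end{equation}
Here $e$ is a positive integer, $h$ is the hyperplane class, and $Z$ is supported on $T\times X$ with ${\rm codim}\,T\geq s+1$.

For $s=0$, the least possible $e$ is a stable birational invariant. Voisin \cite{V13} related its cohomological version for threefolds to the Abel-Jacobi map and to the minimal class of the intermediate Jacobian. She later showed that it can be studied by degeneration (\cite{V15}, see also \cite{CTP}). The analogous integers for $s>0$ are the higher torsion orders of \cite{CL}.

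By the work of Schreieder \cite{S19}, Hotchkiss \cite{Ho} and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}, a very general hypersurface of degree at least $4$ and positive dimension has no integral decomposition of the diagonal. The same is true of the very general cubic threefold \cite{EGFS}. Cubics of higher dimension have resisted, one difficulty being that a singular irreducible cubic is rational unless it is a cone. Two questions arise.

\begin{question}\label{q1}
For $X$ a very general cubic of dimension $n$, what is the smallest $s$ for which one cannot take $e=1$ in (\ref{decomp})?
\end{question}

\begin{question}\label{q2}
Let $F_s(X)$ be the variety of $s$-planes contained in $X$. For which $s$ is it stably rational?
\end{question}

Note that $F_0(X)=X$. For general $X$, and $s$ as in Theorem \ref{elv}, $F_s(X)$ is a smooth connected Fano variety \cite{DM}.

Put $T_0=1$ and $T_{r+1}=2^{T_r}$, and let $\log^*n$ be the least $r$ such that $T_r\geq n$. Our main result is the following.

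\begin{theo}\label{main}
There is an absolute constant $c$ with the following property. Let $X$ be a very general complex cubic hypersurface of dimension $n$, and assume
$$c+2\log^*n\leq s\leq n^{1/3}.$$

i) The generic $s$-plane of $X$, defined over the function field of $F_s(X)$, is not rationally equivalent over that field to a cycle defined over $\C$.

ii) There is no decomposition (\ref{decomp}) with $e=1$.

iii) The Fano variety $F_s(X)$ has no integral decomposition of the diagonal. In particular it is neither stably rational nor retract rational.
\end{theo}

The expected answer to Question \ref{q1} is $s=0$ for all $n\geq3$. We do not prove this, and the stable rationality problem for $X$ itself is not settled here. Theorem \ref{main} bounds the answer by $c+2\log^*n$ for large $n$, whereas the rational decomposition exists at least up to $s$ of the order of $\sqrt{2n}$. The constant $c$ is effective but large, and we have not tried to optimize it.

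We deduce Theorem \ref{main} from a statement on $0$-cycles.

\begin{theo}\label{ci}
There is an absolute constant $c_0$ such that, for $D\geq c_0$ and $s\geq c_0+2\log^*D$, a very general complete intersection of dimension $D$ of one cubic and $s$ quadrics has no integral decomposition of the diagonal.
\end{theo}

Earlier results on complete intersections of small degrees can be found in \cite{CL} and \cite{NO}.

The obstruction we use is Schreieder's \cite{S19}, \cite{S21}. As in \cite{BBPZ}, the required quadric bundle appears in a weighted degeneration along a toric variety. We also borrow from that paper the use of Segre coordinates, and the idea of producing the diagonal terms of the quadric one at a time. The equations of \cite{BBPZ} are products of two quadrics, so they have degree $4$. Two further constructions let us work in degree $3$. The first (Lemma \ref{relay}) imposes a large number of quadratic relations at the cost of a single quadric. The second (Lemma \ref{sets}) separates repeated square classes at the cost of a bounded number of quadrics.

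Section \ref{prelim} recalls the obstruction and puts it in the form we need. Theorem \ref{ci} is proved in Section \ref{secci}, and Theorem \ref{main} in Section \ref{seccubic}.

\section{Preliminaries on degenerations and unramified cohomology}\label{prelim}

A variety $V$ over an algebraically closed field $k$ has an \emph{integral decomposition of the diagonal} if its generic point is rationally equivalent, on $V_{k(V)}$, to a $0$-cycle defined over $k$. Smooth projective retract rational varieties have this property \cite{CTP}.

We call a complete intersection \emph{very general} if the coefficients of its equations are algebraically independent over $\Q$. Any rational equivalence is defined over a finitely generated field. Hence a decomposition for a very general complete intersection over $\C$ gives one for every very general complete intersection of the same type over $\overline{\C((\tau))}$.

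The following criterion is due to Schreieder (\cite[Lemma 2.4, Theorem 9.2]{S19}, \cite[Proposition 6.1]{S21}). We state it as in \cite[Theorem 2.1, Lemma 2.2]{BBPZ}.

\begin{theo}\label{schr}
Let $\mathcal X$ be proper and flat over $\C[[\tau]]$, with integral geometric generic fiber. Let $Y$ be a generically reduced component of the special fiber $\mathcal X_0$. Let $Y\rightarrow S$ be a surjective morphism to a proper variety of dimension $m\geq1$, whose generic fiber is a smooth projective quadric $\mathcal Q$ over $K=\C(S)$. Let $H\subset\mathcal Q$ be a smooth integral closed subvariety and let $\alpha\in H^m(K,\Z/2)$. Assume that:
\begin{enumerate}
\item the image of $\alpha$ in $H^m(K(\mathcal Q),\Z/2)$ is nonzero and unramified over $\C$;
\item $\alpha$ vanishes over $K(H)$;
\item $\mathcal X_0$ is smooth at the points of $\mathcal Q\setminus H$.
\end{enumerate}
Then no smooth projective variety birational to the geometric generic fiber of $\mathcal X$ has an integral decomposition of the diagonal.
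\end{theo}

For $a\in\Z^m$, we write $z^a$ for the corresponding monomial in $z_1,\ldots,z_m$. The image of $a$ in $(\Z/2)^m$ is called its \emph{class}. Our degenerations will be recorded as follows.

\begin{Defi}\label{chart}
Let $N=m+\rho+s$ and
$$A=\Q[z_1^{\pm1},\ldots,z_m^{\pm1},\eta_1,\ldots,\eta_\rho,\zeta_1,\ldots,\zeta_s,\tau].$$
A chart of rank $m$, with $N$ variables and $s$ quadrics, consists of the following data.

(a) A homomorphism $P\mapsto\widehat P$ of $\Q[\tau^{\pm1}]$-algebras from $\Q[\tau^{\pm1},x_1,\ldots,x_N]$ to $A[\tau^{-1}]$, inducing an open immersion, such that $\widehat x_i\in z^{a_i}+\tau A$ for some $a_i\in\Z^m$.

(b) Polynomials $Q_1,\ldots,Q_s$ of degree $\leq2$ in $x$, such that $\widehat Q_j\in z^{b_j}\zeta_j+\tau A$ for some $b_j\in\Z^m$.

(c) Polynomials $P_k$ of degree $\leq3$ in $x$, a partition $\{1,\ldots,\rho\}=\bigsqcup I_k$ and points $\mu_l\in\Z^m$, such that $\widehat P_k\in\sum_{l\in I_k}z^{\mu_l}\eta_l^2+\tau A$.
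\end{Defi}

We put $x_0=1$ and $a_0=0$. We call $a_0,\ldots,a_N$ the \emph{exponents} of the chart, the $P_k$ its \emph{cubics}, and the $\mu_l$ its \emph{weights}.

\begin{prop}\label{criterion}
Consider a chart with $\rho\geq3$ whose weights have pairwise distinct classes. Assume there are a finite set $\Sigma\subset\Z^m$ with pairwise distinct classes, and points $\kappa,p\in\Z^m$, such that:

(i) $p/2$ lies in the interior of the convex hull of $\Sigma$ in $\mathbb R^m$;

(ii) $\kappa+p$ has the class of a weight, and $\kappa$ does not;

(iii) $\kappa+p$ and all the points $\kappa+a+a'$ with $a,a'\in\Sigma$ are sums of three exponents.

\noindent Then a very general complete intersection of one cubic and $s$ quadrics in $\PP^N$ has no integral decomposition of the diagonal.
\end{prop}

{\bf Proof.} Choose a transcendental number $\lambda\in\C$. Following the pattern of \cite{S19}, put
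$$g=\sum_{a\in\Sigma}z^a,\qquad f=z^\kappa(g^2-\lambda^2z^p),\qquad \sigma=\sum_lz^{\mu_l}\eta_l^2 .$$
Over $K=\C(z_1,\ldots,z_m)$, let $\mathcal Q$ be the quadric $\sigma+f\eta_0^2=0$, and let $H$ be its section by $\eta_0=0$. Let $\alpha$ be the symbol $(z_1,\ldots,z_m)$ and let $\Pi=\bigotimes_i\langle1,z_i\rangle$ be its Pfister form. The symbol vanishes over any field over which $\Pi$ is isotropic. A diagonal form whose entries are monomials of distinct classes is a subform of $\Pi$. This applies to $\sigma$, so $\alpha$ vanishes over $K(H)$.

We check that $\alpha$ is unramified in $K(\mathcal Q)$. Let $w$ be a discrete valuation of this field, trivial on $\C$. If all the $z_i$ are units, there is nothing to prove. Otherwise we show that $\Pi$ is isotropic over the completion. Suppose it is not. Then $w(g)=\min_{a\in\Sigma}w(z^a)$, since a cancellation would make $\langle z^a\rangle_{a\in\Sigma}$ isotropic by Hensel's lemma. By (i) we get $w(g^2)<w(z^p)$, so $f/z^\kappa$ is a square in the completion. By (ii), the isotropic form $\sigma\perp\langle f\rangle$ is then a subform of $\Pi$, which is a contradiction.

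Next suppose that $\alpha$ vanishes in $K(\mathcal Q)$. Then it already vanishes when $\C$ is replaced by some finite extension of $\overline\Q(\lambda)$. Divide $f$ by $\lambda^2$ and specialize at a place over $\lambda=\infty$. We find that $\alpha$ vanishes over the function field of the smooth quadric $\sigma-z^{\kappa+p}\eta_0^2=0$ over $\overline\Q(z)$. This quadric has a rational point by (ii), so its function field is purely transcendental over $\overline\Q(z)$. This is impossible, as $\alpha\neq0$ over $\overline\Q(z)$.

By (iii) there is a polynomial $P_0\in\C[x]$ of degree $\leq3$ with $\widehat P_0\equiv f$ modulo $\tau$. Let $P',Q_1',\ldots,Q'_s\in\C[x]$ have degrees $3,2,\ldots,2$ and coefficients algebraically independent over $\Q(\lambda)$. The equations
\begin{equation}\label{equations}
Q_j+\tau Q'_j=0\quad(1\leq j\leq s),\qquad P_0+\sum_{k}P_k+\tau P'=0,
\end{equation}
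where the sum is over the cubics of the chart, define a very general complete intersection $V\subset\PP^N$ over $\C((\tau))$. After the substitution $x\mapsto\widehat x$, they define a scheme $\mathcal U\subset\mathbb G_m^m\times\mathbb A^\rho\times\mathbb A^s$ over $\C[[\tau]]$. Its generic fiber is open in $V$, and its special fiber is given by
$$\zeta_1=\cdots=\zeta_s=0,\qquad\sigma+f=0.$$
By the Jacobian criterion, $\mathcal U$ is smooth over $\C[[\tau]]$ at the points of the special fiber where $f\neq0$. Let $\mathcal X$ be the closure of the generic fiber of $\mathcal U$ in $\PP^m\times\PP^\rho\times\PP^s$. It coincides with $\mathcal U$ near these points. Their closure is a component $Y$ of $\mathcal X_0$, with generic fiber $\mathcal Q$ over $S=\PP^m$. Theorem \ref{schr} now applies. \cqfd

\section{On complete intersections of a cubic and few quadrics}\label{secci}

\subsection{Operations on charts}

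Replacing $\tau$ by $\tau^M$ in a chart gives a chart with the same exponents and weights, in which $\widehat x_i\equiv z^{a_i}$ modulo $\tau^M$. We do this, with $M$ large, before each operation below. If $a$ is an exponent, $x[a]$ denotes a variable with exponent $a$. There are three elementary ways of adding a variable $y$.

\medskip
(I) Increase the rank by one and put $\widehat y=z_{m+1}$.

\medskip
(Q) Assume $\nu+a=b+b'$, where $a,b,b'$ are exponents. Put $\widehat y=z^\nu+\tau\zeta$ with $\zeta$ new, and add the quadric $\tau^{-1}(x[a]y-x[b]x[b'])$. It reduces to $z^a\zeta$ modulo $\tau$.

\medskip
(C) Assume $\mu+\nu=a+a'$ and $\mu+2\nu=b+b'+b''$, where $\mu,a,a',b,b',b''$ are exponents. Put $\widehat y=z^\nu+\tau\eta$ with $\eta$ new, and add the cubic
$$\tau^{-2}\big(x[\mu]y^2-2x[a]x[a']y+x[b]x[b']x[b'']\big).$$
It reduces to $z^\mu\eta^2$ modulo $\tau$. We say that $\nu$ is added \emph{with weight} $\mu$.

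\medskip
The fourth operation adds many products at once, with only one quadric.

\begin{lemm}\label{relay}
Let $r\geq2$ and let $f_i,\alpha_i,\beta_i\in\Z^m$ for $1\leq i\leq r$. Assume that all the $f_i$ and $f_i+\alpha_i$ are exponents of a chart, and that so are
$$\alpha_i+\beta_j,\quad\beta_j-\alpha_j,\quad f_j+\beta_j,\quad f_i+\alpha_i+\beta_j,\quad f_i-\alpha_j\qquad(i<j).$$
Then one can add variables with exponents $2f_i+\alpha_i$ $(1\leq i\leq r)$ and $f_i+f_j$ $(i<j)$, together with one quadric and one cubic. The new weights are
$$\alpha_i+\beta_j\quad(i<j),\qquad\beta_j-\alpha_j\quad(2\leq j\leq r).$$
\end{lemm}

{\bf Proof.} Call the new variables $w_i$ and $y_{ij}$. For $i<j$, consider the cubic polynomial
\begin{align*}
P_{ij}={}&x[\alpha_i+\beta_j]\,y_{ij}^2-2x[f_i+\alpha_i]\,x[f_j+\beta_j]\,y_{ij}-x[\beta_j-\alpha_j]\,w_iw_j\\
&+x[f_j]\,x[f_j+\beta_j]\,w_i+x[f_i+\alpha_i+\beta_j]\,x[f_i-\alpha_j]\,w_j .
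\end{align*}
When each $x[a]$ is replaced by $z^a$, it becomes
\begin{equation}\label{det}
z^{\alpha_i+\beta_j}(y_{ij}-z^{f_i+f_j})^2-z^{\beta_j-\alpha_j}(w_i-z^{2f_i+\alpha_i})(w_j-z^{2f_j+\alpha_j}).
\end{equation}
Indeed, the two terms of (\ref{det}) which involve no new variable cancel, as in the expansion of a symmetric $3\times3$ determinant.

With new symbols $\eta_{ij},\eta_j,\zeta$, put $S_0=0$, $S_j=\tau^{j+1}\eta_j$ for $0<j<r$, and $S_r=\tau^{r+1}\zeta$. Define
$$\widehat y_{ij}=z^{f_i+f_j}+\tau^j\eta_{ij},\qquad\widehat w_j=z^{2f_j+\alpha_j}+S_j-S_{j-1}.$$
For $\tau\neq0$ this is an invertible affine change of the new variables. We take
$$P=\sum_{i<j}\tau^{-2j}P_{ij},\qquad Q=\tau^{-r-1}\sum_i\big(w_i-x[f_i]\,x[f_i+\alpha_i]\big).$$
If $M>2r$, then $\widehat Q\equiv\zeta$ modulo $\tau A$, and (\ref{det}) gives
\begin{align*}
\widehat P&\equiv\sum_{i<j}z^{\alpha_i+\beta_j}\eta_{ij}^2-\sum_{j=2}^r\tau^{-2j}z^{\beta_j-\alpha_j}S_{j-1}(S_j-S_{j-1})\\
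&\equiv\sum_{i<j}z^{\alpha_i+\beta_j}\eta_{ij}^2+\sum_{j=2}^rz^{\beta_j-\alpha_j}\eta_{j-1}^2 ,
\end{align*}
because $S_{j-1}S_j$ is divisible by $\tau^{2j+1}$. \cqfd

\subsection{Proof of Theorem \ref{ci}}

We first construct charts in which classes are allowed to repeat a bounded number of times. Write $C_m=\{0,1\}^m$ and $\omega_m=(1,\ldots,1)\in C_m$.

\begin{lemm}\label{tower}
For every $L\geq5\cdot2^{16}$ there is a chart with $L$ variables, of some rank $m$, with $q(L)\leq120+2\log^*L$ quadrics. The function $q$ is nondecreasing, and the following hold.

(a) Every point of $C_m$ is an exponent.

(b) The exponents $a_1,\ldots,a_L$ have nonzero classes. The variables can be colored with $16$ colors so that those of a given color have exponents of distinct classes.

(c) The cubics can be colored with $16$ colors so that the weights of a given color have distinct classes. One of the weights of color $1$ is $0$, and none of them has the class of $\omega_m$.
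\end{lemm}

To remove the repetitions, we will replace each variable by several copies of it, multiplied by monomials in auxiliary variables. We say that a finite ordered set $B\subset\Z^d$, with first element $\theta$, is \emph{reproducing} if there is a map $w:B\setminus\{\theta\}\rightarrow B$ with two properties. First, the classes of the $w(\beta)$ are pairwise distinct. Second, each $\beta+w(\beta)$ is a sum of two elements of $B$, possibly equal, which precede $\beta$.

Let $\varepsilon_1,\ldots,\varepsilon_d$ be the basis of $\Z^d$, and put
$$\Delta=\{\varepsilon_1,\ldots,\varepsilon_d,-\varepsilon_1-\cdots-\varepsilon_d\}.$$

\begin{lemm}\label{sets}
There exist an integer $d\geq2$, points $\gamma_1,\ldots,\gamma_{16}\in\Z^d$, and reproducing sets $B_1,\ldots,B_{16}\subset\Z^d$ of the same cardinality $b\geq8$, such that:

(a) the sets $B_1,\ldots,B_{16},\{\gamma_1\},\ldots,\{\gamma_{16}\}$ have pairwise disjoint images modulo $2$;

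(b) every sum $B_\chi+B_{\chi'}$ contains $\gamma_1$;

(c) every sum $B_\chi+B_{\chi'}+B_{\chi''}$ contains the set
$$\Gamma=\{\gamma_1,\ldots,\gamma_{16}\}\cup(\gamma_1+\Delta+\Delta).$$
\end{lemm}

We postpone the proofs of these two lemmas and first deduce the theorem.

\medskip
{\bf Proof of Theorem \ref{ci}.} Fix the data of Lemma \ref{sets}, and let $\theta_\chi$ be the first element of $B_\chi$. Take a chart $\mathcal M$ as in Lemma \ref{tower}. Denote its variables by $X_1,\ldots,X_L$ and their colors by $\chi(i)$. Put $X_0=1$ and $\chi(0)=1$.

\medskip
{\it Step 1: the copies.} We build an auxiliary chart $\mathcal M'$ on the lattice $\Z^L\oplus\Z^d$, with torus coordinates $X_1,\ldots,X_L,t_1,\ldots,t_d$. Write $[i]$ for the $i$-th basis vector of $\Z^L$, and put $[0]=0$.

By (I), introduce the exponents $\varepsilon_j$ and $[i]+\theta_{\chi(i)}$ for $i\geq1$; they form a basis of the lattice. By (Q), we can add or subtract any $\varepsilon_j$ from an exponent. So a fixed number $c_1$ of operations (Q) makes all points of $B_1\cup\cdots\cup B_{16}$ exponents.

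Now take $i=1,\ldots,L$ in turn. Let $i'<i$ be the last positive index of the same color as $i$, and let $i'=0$ if there is none. For the elements $\beta\neq\theta_{\chi(i)}$ of $B_{\chi(i)}$, in order, add $\nu=[i]+\beta$ with weight $\mu=[i']+w(\beta)$. This is allowed by (C): if $\beta+w(\beta)=\beta'+\beta''$ with $\beta',\beta''$ preceding $\beta$, then
\begin{align*}
\mu+\nu&=([i']+\beta')+([i]+\beta''),\\
\mu+2\nu&=([i']+\beta)+([i]+\beta')+([i]+\beta'').
\end{align*}
We obtain variables $x_{i,\beta}$ with exponent $[i]+\beta$, for $0\leq i\leq L$ and $\beta\in B_{\chi(i)}$.

Finally, fix $j$ with $0\leq j\leq b-1$, and let $i$ be the last index of color $1$. Add $j$ more variables of exponent $0$ by (C), using $j$ of the weights $[i]+w(\beta)$, $\beta\in B_1\setminus\{\theta_1\}$.

\medskip
{\it Step 2: composition.} In $\mathcal M'$, the substitution is polynomial in the $X_i$. It is triangular, and it induces an open immersion without inverting the $X_i$. Replace $\tau$ by $\tau^M$ in $\mathcal M'$, and then replace each $X_i$ by the element $\widehat X_i$ given by $\mathcal M$. This yields a substitution as in Definition \ref{chart}(a) on the lattice $\Z^m\oplus\Z^d$, with
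\begin{equation}\label{copies}
\widehat x_{i,\beta}\equiv t^\beta\widehat X_i\pmod{\tau^M}.
\end{equation}
We keep the quadrics and cubics of $\mathcal M'$. A weight $[i]+w(\beta)$ of $\mathcal M'$ becomes $(a_i,w(\beta))$.

Let $P$ be a cubic of $\mathcal M$, of color $\chi$. Write it as a combination of products $X_{i_1}X_{i_2}X_{i_3}$, allowing the index $0$. Using Lemma \ref{sets}(c), replace each product by
$$x_{i_1,\beta_1}x_{i_2,\beta_2}x_{i_3,\beta_3},\qquad\beta_1+\beta_2+\beta_3=\gamma_\chi .$$
For $M$ large, (\ref{copies}) shows that the resulting cubic is congruent to $t^{\gamma_\chi}\widehat P$ modulo $\tau$ after substitution. So a weight $\mu$ of $P$ becomes $(\mu,\gamma_\chi)$. We treat the quadrics of $\mathcal M$ in the same way, using Lemma \ref{sets}(b). The result is a chart with $d+c_1+bL+j$ variables and $c_1+q(L)$ quadrics.

\medskip
{\it Step 3: verification of the criterion.} The weights of this chart have distinct classes. Indeed, by Lemma \ref{sets}(a), the class of the $\Z^d$-component of a weight determines whether it comes from $\mathcal M$ or from $\mathcal M'$, and also determines the color. In the first case we conclude by Lemma \ref{tower}(c). In the second case, the class of $w(\beta)$ determines $\beta$, and the class of $a_i$ determines $i$ by Lemma \ref{tower}(b).

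We apply Proposition \ref{criterion} with
$$\Sigma=C_m\times\Delta,\qquad\kappa=(\omega_m,\gamma_1),\qquad p=(\omega_m,0).$$
The classes of $\Sigma$ are distinct. The point $p/2$ is the center of the product of a cube and a simplex, so (i) holds. Condition (ii) is the last assertion of Lemma \ref{tower}(c). Condition (iii) follows from Lemma \ref{tower}(a) and Lemma \ref{sets}(c).

This proves the theorem for $c_1+q(L)$ quadrics, in dimension
$$D=d+bL+j-q(L)-1.$$
Since $q$ is nondecreasing and $q(L)\leq120+2\log^*L$, these numbers cover all large integers $D$ as $L$ and $j$ vary, and we may take $L\leq D$. Further operations (Q) increase the number of quadrics without changing $D$ or the weights. Hence every $s\geq c_1+120+2\log^*D$ is allowed. \cqfd

{\bf Proof of Lemma \ref{tower}.} Let $e_1,e_2,\ldots$ be the basis vectors.

\medskip
{\it Filling a cube.} Suppose that all points of $C_m$ with at most two nonzero coordinates are exponents. We add the missing points $\nu\in C_m$ in increasing order of $\sum\nu_i2^i$. Let $i_1<i_2<i_3$ be the first three indices where $\nu$ has coordinate $1$. Let $\mu=\mu(\nu)$ be obtained from $\nu$ by exchanging $0$ and $1$ in all positions $\leq i_3$. Then
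\begin{align*}
\mu+\nu&=(\mu+e_{i_1})+(\nu-e_{i_1}),\\
\mu+2\nu&=(\mu+e_{i_1}+e_{i_2})+(\nu-e_{i_1})+(\nu-e_{i_2}).
\end{align*}
The point $\mu$ and all the terms on the right lie in $C_m$ and precede $\nu$. So $\nu$ can be added with weight $\mu(\nu)$.

The rule $\nu\mapsto\mu(\nu)$ does not depend on $m$. It is injective, because $i_3$ is the position of the third zero of $\mu(\nu)$. We have $\mu(e_1+e_2+e_3)=0$, and $\mu(\nu)\neq\omega_m$. All cubics introduced in this way receive color $1$.

We start in rank $16$. We obtain the $120$ points $e_i+e_j$, $i<j$, by (Q), and we fill $C_{16}$.

\medskip
{\it One round.} Suppose that the rank is $m\geq16$ and that $C_m$ is filled. Put $k=\lfloor(m-2)/2\rfloor$ and choose $r$ with $2\leq r\leq2^k$. We pass to rank $m'=m+r-1$ using two quadrics.

Put $C=C_{m-1}$, $\omega=\omega_{m-1}$, and $f_i=e_{m+i-1}$ for $1\leq i\leq r$. Choose distinct points $\alpha_1,\ldots,\alpha_r$ in $e_{m-1}+C_k$. Choose distinct points $\beta_1,\ldots,\beta_r$ of $C$ supported in the positions $k+1,\ldots,2k$. Then the $r^2$ points $\alpha_i+\beta_j$ are distinct points of $C$. The points of $f_1+C$ are already exponents. We proceed as follows.

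\begin{enumerate}
\item Add $f_1-\omega$ by (Q).
\item For $a\in C\setminus\{0,\omega\}$, add $f_1-a$ with weight $f_1+a$. The two sums required in (C) are $f_1+f_1$ and $(f_1+\omega-a)+(f_1-\omega)+f_1$.
\item For $i=2,\ldots,r$ in turn, add $f_i$ by (I). Then, for each nonzero $a\in C\cup(-C)$, add $f_i+a$ with weight $f_{i-1}-a$. The two sums are $f_{i-1}+f_i$ and $(f_{i-1}+a)+f_i+f_i$.
\item For $2\leq j\leq r$, add $\beta_j-\alpha_j$ with weight $f_j+\alpha_j$. The two sums are $f_j+\beta_j$ and $(f_j-\alpha_j)+\beta_j+\beta_j$.
\item Apply Lemma \ref{relay}, whose hypotheses are now satisfied.
\item Fill $C_{m'}$. This is possible since steps 3 and 5 supply all its missing points with at most two nonzero coordinates.
\end{enumerate}

For $r=2^k$ we have $m'/4\geq2^{(m-7)/2}\geq2^{m/4}$. We take $r$ maximal in every round except possibly the last. Then any prescribed rank $m\geq16$ is reached in at most $\log^*m$ rounds.

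\medskip
{\it Counting classes.} Call the index of the last nonzero coordinate of a class its \emph{height}. The exponents outside the cube which are introduced in the round from $m$ to $m'$ are of three kinds:
$$f_i-a\quad(a\in C\setminus\{0\}),\qquad\beta_j-\alpha_j,\qquad2f_i+\alpha_i .$$
Within each kind, the classes are distinct and nonzero. Their heights lie in $[m,m']$ for the first kind, and equal $m-1$ for the other two. So over all rounds a given class occurs at most twice in the first kind, and at most once in each of the others. Counting the cube itself, each nonzero class belongs to at most $5$ variables, and the zero class only to $x_0$.

The weights of step 5 have the distinct classes $\alpha_i+\beta_j$, with $i\leq j$, of height $m-1$. We can therefore give color $2$ to the cubics of step 5 in all rounds. The weights of steps 2, 3 and 4 have heights in $\{m\}$, $[m,m'-1]$ and $[m+1,m']$ respectively. Over all rounds, a given class thus occurs among them at most $1+2+1=4$ times.

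\medskip
{\it The number of variables.} Given $L$, stop at the rank $m$ for which $5\cdot2^m\leq L<10\cdot2^m$. At this point there are between $2^m-1$ and $5(2^m-1)$ variables. For each nonzero $\nu\in C_m$, add up to $10$ further variables of exponent $\nu$, with weight $\nu$, so that the total becomes $L$.

Each class now belongs to at most $15$ variables, which gives (b). The cubics not yet colored have one weight each, and a class occurs among these weights at most $14$ times. The remaining $14$ colors therefore suffice for (c). The number of quadrics is $120$ plus twice the number of rounds. \cqfd

{\bf Proof of Lemma \ref{sets}.} Write $e,u,v$ for $\varepsilon_1,\varepsilon_2,\varepsilon_3$. The first row of the following table is a reproducing set $B$:
$$\begin{array}{c|cccccccc}
\beta&0&e&u&e-u&v&u-v&v+e&-e\\ \hline
w(\beta)&&-e&e-u&u&u-v&v&0&v+e\\
\beta+w(\beta)&&0+0&0+e&0+e&0+u&0+u&v+e&0+v
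\end{array}$$
Take $d$ large, and put $\theta_\chi=\varepsilon_{3+\chi}$ and $\gamma_\chi=\varepsilon_{19+\chi}$. Start with $B_\chi=\theta_\chi+B$, so that (a) holds.

Suppose the classes of $\beta$ and $\beta+e$ do not occur in any of the sets listed in (a). Then we may append to $B_\chi$ the two points $\beta$ and $2\theta_\chi+e-\beta$, and let $w$ exchange them. Their sum is $\theta_\chi+(\theta_\chi+e)$, so $B_\chi$ is still reproducing, and (a) is preserved.

We treat the conditions in (c) one at a time. Let $U\subset(\Z/2)^d$ consist of the classes used so far and their translates by $e$. Given $\gamma\in\Gamma$ and $(\chi,\chi',\chi'')$, we look for $\beta,\beta',\beta''$ with sum $\gamma$, whose classes lie outside $U$ and are pairwise distinct modulo $e$. These six requirements exclude at most $(3|U|+6)2^d$ of the $4^d$ pairs of classes of $(\beta,\beta')$. Once such points are found, we append the corresponding pairs to $B_\chi$, $B_{\chi'}$ and $B_{\chi''}$.

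The conditions in (b) are treated likewise, with $\beta+\beta'=\gamma_1$. Here the two classes are automatically distinct modulo $e$, and at most $2|U|$ classes of $\beta$ are excluded.

There are $O(d^2)$ conditions in all, so $|U|=O(d^2)$ throughout, and the process can be completed when $d$ is large. Since we run through all ordered pairs and triples of colors, each $B_\chi$ receives the same number of points. \cqfd

\section{Linear spaces on cubics and decomposition of the diagonal}\label{seccubic}

We assume in this section that $s\geq5$ and $n\geq s^3$. Put $N=n+1-s$. Let $P,Q_1,\ldots,Q_s$ be very general forms of degrees $3,2,\ldots,2$ on $\C^{N+1}$, and let $b_i$ be the polar form of $Q_i$. Consider the smooth complete intersections
$$W=\{Q_1=\cdots=Q_s=0\}\subset\PP^N,\qquad V=W\cap\{P=0\}.$$
Thus ${\rm dim}\,V=n-2s$. Let $F=\C(V)$, and let $v\in F^{N+1}$ represent the generic point of $V$.

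\begin{lemm}\label{linear}
There are a subspace $\Lambda\subset\C^{N+1}$ of dimension $\delta=s(s+3)/2$ on which all the $Q_i$ vanish, and a linear map $y_0:\C^s\rightarrow\C^{N+1}$, such that the map
$$\ell\mapsto\Big(\sum_iu_ib_i(v,\ell),\ \sum_iu_ib_i(y_0(u),\ell)\Big)$$
sends $\Lambda\otimes F$ onto the space of pairs consisting of a linear form and a quadratic form in $u=(u_1,\ldots,u_s)$.
\end{lemm}

{\bf Proof.} Consider the data $(\Lambda,v_0,P,Q_1,\ldots,Q_s)$ such that $v_0\notin\Lambda$, the $Q_i$ vanish on $\Lambda$, and $P$ and the $Q_i$ vanish at $v_0$. They form a vector bundle over the space of pairs $(\Lambda,v_0)$, hence an irreducible variety. We impose two open conditions:

(a) the map $\C^{N+1}\rightarrow(\Lambda^*)^s$, $x\mapsto(b_i(x,\cdot))_i$, is surjective;

(b) the map $\Lambda\rightarrow\C^s$, $\ell\mapsto(b_i(v_0,\ell))_i$, is surjective.

Our assumptions give $N+1\geq(s+1)\delta$, so these conditions can be met. Namely, choose coordinates including $p_k$ and $q_{ik}$, for $i\leq s$ and $k\leq\delta$, and put $Q_i=\sum_kp_kq_{ik}$. Let $\Lambda$ be the coordinate subspace of the $p_k$, and let $v_0$ have $q_{ii}=1$ and all other coordinates $0$.

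Under (a), the map ${\rm Hom}(\Lambda,\C^{N+1})\rightarrow(S^2\Lambda^*)^s$ is onto, so $\Lambda$ deforms along with the $Q_i$. Hence general quadrics contain such a subspace, and our irreducible variety dominates the space of the forms $(P,Q_i)$. We can therefore satisfy (a) and (b) for our very general forms.

The kernel in (b) has dimension $s(s+1)/2$. By (a) we may prescribe the linear forms $b_i(y_0(u),\cdot)$ on $\Lambda$ arbitrarily. We choose $y_0$ so that this kernel maps onto the quadratic forms in $u$. The map in the statement is then surjective with $v_0$ in place of $v$, hence also at the generic point. \cqfd

\subsection{A singular cubic}

Consider the cubic of dimension $n$
$$X_0=\Big\{P(x)+\sum_{i=1}^su_iQ_i(x)=0\Big\}\subset\PP^{N+s}.$$
It contains the $(s-1)$-plane $\{x=0\}$. Over $F$, it also contains the $s$-plane $L_v$ spanned by this $(s-1)$-plane and $(v,0)$. We call a cycle class over $F$ \emph{constant} if it comes from a cycle defined over $\C$.

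\begin{prop}\label{cayley}
If $[L_v]\in CH_s(X_{0,F})$ is constant, then $V$ has an integral decomposition of the diagonal.
\end{prop}

{\bf Proof.} We use the classical Cayley construction. The blow-up $\widetilde X_0$ of $X_0$ along $\{x=0\}$ is the divisor $u_0P+\sum u_iQ_i=0$ in a $\PP^s$-bundle over $\PP^N$. It is smooth because $V$ is. It contains the restriction $\pi:\PP_V\rightarrow V$ of this bundle; call the inclusion $j$. Define
$$\phi=\pi_*j^*:CH_s(\widetilde X_{0,F})\rightarrow CH_0(V_F).$$
The normal bundle of $j$ restricts to $\Omega_{\PP^s}(1)$ on a fiber of $\pi$. So the fiber $\widetilde L_v$ over $v$ satisfies $\phi(\widetilde L_v)=(-1)^s[v]$.

The exceptional divisor $E=\{\sum u_iQ_i=0\}\subset\PP^N\times\PP^{s-1}$ is smooth. It meets $\PP_V$ transversally along $V\times\PP^{s-1}$, and the inclusion of the latter in $E$ factors through $W\times\PP^{s-1}$. Therefore $\phi$ sends classes supported on $E$ into the image of the restriction map $CH_1(W_F)\rightarrow CH_0(V_F)$. By Lemma \ref{curves} below, this image consists of constant classes.

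If $[L_v]$ is constant, the localization sequence shows that $[\widetilde L_v]$ is the sum of a constant class and a class supported on $E$. Applying $\phi$, we find that $[v]$ is constant. \cqfd

\begin{lemm}\label{curves}
Every class in $CH_1(W_F)$ is constant.
\end{lemm}

{\bf Proof.} The blow-up of $\PP^N$ along $\PP(\Lambda)$ is a $\PP^\delta$-bundle over $\PP^{N-\delta}$. Each $Q_i$ defines on it a divisor of degree $1$ on the fibers. Let $\widetilde W$ be the intersection of these divisors. The fibers of $p:\widetilde W\rightarrow\PP^{N-\delta}$ are linear spaces of dimension at least $k=\delta-s\geq1$. The map $\widetilde W\rightarrow W$ is an isomorphism away from the linear space $\PP(\Lambda)$, so it is enough to treat $\widetilde W$.

Pulling back to the bundle and intersecting with the $s$ divisors gives maps
$$p^!:CH_i(\PP^{N-\delta}_F)\rightarrow CH_{i+k}(\widetilde W_F),$$
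whose images consist of constant classes. For a subvariety $Z$, the class $p^![Z]$ is supported over $Z$. On the fiber over the generic point of $Z$, it is the class of a $k$-plane.

Let $h$ be the pull-back of the hyperplane class of $\PP^N$. A curve in $\widetilde W_F$ which dominates a curve $Z$ is then rationally equivalent to a multiple of $h^kp^![Z]$, modulo curves in closed fibers. A curve in the fiber over a closed point $Z$ is equivalent to a multiple of $h^{k-1}p^![Z]$. \cqfd

\subsection{Deformation to a very general cubic}

Put $f(u)=-\sum_iu_iQ_i(y_0(u))$. Let $G(x,u)$ be a complex cubic form whose coefficients are algebraically independent over the field generated by those of $P$, $Q_i$ and $f$. Let $\mathcal X\subset\PP^{n+1}_{\C[[\tau]]}$ be defined by
$$\Phi=P(x)+\sum_iu_iQ_i(x)+\tau^2f(u)+\tau^3G(x,u).$$
Its special fiber is $X_0$, and its generic fiber is a very general cubic.

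\begin{prop}\label{lift}
The plane $L_v$ lifts to an $s$-plane of $\mathcal X$ defined over $F[[\tau]]$.
\end{prop}

{\bf Proof.} We look for a plane of the form $(t,u)\mapsto(tv'+\tau y(u),u)$, where $v'$ lifts $v$ and $y$ is linear in $u$. Substitute this in $\Phi$. The coefficient of $t$ is divisible by $\tau$, and the coefficient of $t^0$ by $\tau^2$; divide them accordingly. Modulo $\tau$, the resulting system in $(v',y)$ is
\begin{equation}\label{first}
P(v')=0,\qquad Q_1(v')=\cdots=Q_s(v')=0,
\end{equation}
\begin{equation}\label{second}
\sum_iu_ib_i(v',y(u))=0,\qquad\sum_iu_iQ_i(y(u))+f(u)=0,
\end{equation}
where (\ref{second}) is to hold identically in $u$.

Take $v'=v$ and $y=y_0+y_1$, where $y_1$ takes values in $\Lambda\otimes F$. The $Q_i$ vanish on $\Lambda$, so (\ref{second}) is an affine system in $y_1$. Its linear part is
$$y_1\mapsto\Big(\sum_iu_ib_i(v,y_1(u)),\ \sum_iu_ib_i(y_0(u),y_1(u))\Big).$$
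Write $y_1(u)=\sum_ju_j\ell_j$. Lemma \ref{linear} shows that this map is onto the space of pairs consisting of a quadratic form and a cubic form in $u$. So (\ref{second}) has a solution over $F$ at which its differential in $y$ is surjective. The equations (\ref{first}) do not involve $y$, and their differential in $v'$ is surjective since $V$ is smooth. Hensel's lemma lifts the solution to $F[[\tau]]$. \cqfd

{\bf Proof of Theorem \ref{main}.} Take $c=\max(c_0,5)$. Then $V$ has dimension $n-2s\geq c_0$, and by Theorem \ref{ci} it has no integral decomposition of the diagonal.

Suppose that i) fails, so that the generic $s$-plane of $X$ is equivalent to a cycle $Z_0$ defined over $\C$. The universal plane minus $F_s(X)\times Z_0$ is then equivalent to a cycle supported over a proper closed subset of $F_s(X)$. This relation is defined over a finitely generated field $k$ containing the coefficients of $X$. Since $F_s(X)$ is smooth, any $0$-cycle on it can be moved off that subset. Hence every $s$-plane of $X$, over every extension of $k$, is equivalent to $Z_0$.

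Embed $k$ in some field $\C((\tau^{1/M}))$ so that $X$ becomes the generic fiber of $\mathcal X$. The plane of Proposition \ref{lift} is then equivalent to $Z_0$ over $F((\tau^{1/M}))$. The specialization map on Chow groups \cite[20.3]{Fu} shows that $[L_v]$ is constant. This contradicts Proposition \ref{cayley}, and proves i).

Suppose that (\ref{decomp}) holds with $e=1$, and let both sides act on the generic $s$-plane. The cycle $Z$ acts by zero, because an $s$-cycle can be moved off $T$. So the generic plane is equivalent to $L_s$, contradicting i). This proves ii).

Finally, suppose that the generic point of $F_s(X)$ is equivalent to a $0$-cycle defined over $\C$. Applying the incidence correspondence again contradicts i). This proves iii). \cqfd

\end{document}
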